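# Fuglede's conjecture on the line: bounded tiles are spectral, but spectral sets need not tile

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A set $\Omega\subset\mathbb R^d$ of finite positive measure is *spectral* if $L^2(\Omega)$ has an orthogonal basis of exponentials. Fuglede (1974) conjectured that $\Omega$ is spectral if and only if it tiles by translations. The same definitions apply in $\mathbb Z$ and in $\mathbb Z_N=\mathbb Z/N\mathbb Z$.

**Previous results** (cited from memory). The conjecture holds for convex bodies. This is due to Iosevich–Katz–Tao in the plane and to Lev–Matolcsi (2022) in all dimensions, following work of Greenfeld–Lev. For general sets, Tao (2004) disproved it for $d\ge5$. Work of Matolcsi, Kolountzakis–Matolcsi, Farkas–Révész and Farkas–Matolcsi–Móra disproved both implications for $d\ge3$. I have an unverified recollection of a recent announcement of planar counterexamples. To my knowledge, both implications have remained open on the line.

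For a finite set $A$ of nonnegative integers, put $A(X)=\sum_{a\in A}X^a$. Let $S_A$ be the set of prime powers $s$ for which the cyclotomic polynomial $\Phi_s$ divides $A(X)$. Coven and Meyerowitz (1999) introduced two conditions:

* **(T1)** $|A|=\prod_{s\in S_A}\Phi_s(1)$.
* **(T2)** If $s_1,\dots,s_l\in S_A$ are powers of distinct primes, then $\Phi_{s_1\cdots s_l}$ divides $A(X)$.

They proved that these conditions together imply that $A$ tiles $\mathbb Z$, and that tiles satisfy (T1). Łaba (2002) proved that they imply spectrality. The necessity of (T2) for tiling is the *Coven–Meyerowitz conjecture*. It was known when $|A|$ has at most two prime factors (Coven–Meyerowitz), for square-free periods, and for periods $(pqr)^2$ and some extensions (Łaba–Londner). Spectral sets were known to tile in special cyclic groups, such as $\mathbb Z_{p^nq}$ (Malikiosis–Kolountzakis) and $\mathbb Z_{pqrs}$ (Kiss–Malikiosis–Somlai–Vizer).

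**New results.** We decide both implications for bounded subsets of the line.

**Theorem A.** *Every finite tile of $\mathbb Z$ satisfies (T2). Every bounded measurable tile of $\mathbb R$ is spectral.*

**Theorem B.** *There are a square-free integer $n$ and a set $A$ of $n$ integers that is spectral in $\mathbb Z_{n^2}$ but does not tile $\mathbb Z$. The finite union of unit intervals $A+[0,1)$ is spectral but does not tile $\mathbb R$.*

**Theorem C.** *If $N$ is square-free, a subset of $\mathbb Z_N$ is spectral if and only if it tiles.*

Fibre splitting and reduction to slabs in §2 are ideas of Łaba and Londner. The new step is a congruence showing that the reduction is always available. The construction for Theorem B uses a variant of Keller's condition for cube tilings, and a matrix factorization in the spirit of Diţă's construction of Hadamard matrices.

Throughout, $e(t)=e^{2\pi it}$ and $\widehat f(\chi)=\sum_x f(x)\chi(x)$ on finite groups. Sets are identified with their indicator functions.

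## 2. Proof of Theorem A

Let $A\oplus B=\mathbb Z_N$. For such tilings, $S_A$ and $S_B$ will contain only prime powers dividing $N$. We recall two standard facts.

First, each prime power dividing $N$ lies in $S_A\cup S_B$. The product $\prod_{s\in S_A}\Phi_s(1)$ divides $|A|$, likewise for $B$, and $|A||B|=N$. Hence $S_A$ and $S_B$ partition these prime powers, and (T1) holds.

Second, by Galois conjugation, the vanishing of $\widehat A(\chi)$ depends only on the order of $\chi$. Thus $uA\oplus B=\mathbb Z_N$ for every unit $u$. This gives Sands' observation: *a nonzero element of $A-A$ never has the same order as an element of $B-B$.*

Write $\mathbb Z_N=\mathbb Z_{p^k}\times H$, with $k\geq1$ and $p\nmid|H|$. Let $F\le\mathbb Z_{p^k}$ have order $p$. Let $A_i,B_i\subset H$ be the slices over $i\in\mathbb Z_{p^k}$.

**Lemma 1.** *If $p^k\in S_B$, then $A_i*B_j=A_i*B_{j+t}$ for all $i,j$ and all $t\in F$.*

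*Proof.* Take distinct points $a+b$ and $a'+b'$ in one coset of $F\times\{0\}$. The $H$-components of $a-a'$ and $b-b'$ are opposite. Their first components have a sum of order $p$, so they have equal orders if both are nonzero. By Sands' observation, exactly one of them is zero.

If two equivalence relations together relate every pair, one of them relates every pair. Therefore, on each coset, the first component of exactly one of $a,b$ is constant. Let $C$ be the union of the cosets where this is $a$, and let $D$ be its complement. Denote their slices by $C^l,D^l$.

Split the direct sum $A_i+B_j$ into its intersections $C_{ij}$ with $C^{i+j}$ and $D_{ij}$ with $D^{i+j}$. By definition,
$$A_i*B_j=C_{ij}+D_{ij},\qquad C_{i,j+t}=C_{ij},\qquad D_{i+t,j}=D_{ij}\qquad(t\in F).$$
For a transversal $R$ of $F$ in $\mathbb Z_{p^k}$, it follows that
$$C^l=\sum_{i\in R}\sum_{t\in F}C_{i+t,l-i}\equiv\sum_{i\in R}\Big(\sum_{t\in F}A_{i+t}\Big)*B_{l-i}\pmod p,$$
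because each omitted term $D_{i,l-i}$ occurs $p$ times. Symmetrically,
$$D^l\equiv\sum_{j\in R}A_{l-j}*\Big(\sum_{t\in F}B_{j+t}\Big)\pmod p.$$

Let $\psi$ be a character of $H$ and put $\zeta=e(1/p^k)$. Since $A\oplus B=\mathbb Z_N$, one of $\sum_i\zeta^i\widehat{A_i}(\psi)$ and $\sum_j\zeta^j\widehat{B_j}(\psi)$ vanishes. As $\Phi_{p^k}$ is irreducible over $\mathbb Q(e(1/|H|))$, the corresponding sequence of coefficients is $F$-periodic. So one of the algebraic integers $\widehat{C^l}(\psi)$ and $\widehat{D^l}(\psi)$ is divisible by $p$.

If $\psi\ne1$, these two numbers sum to zero, so both are divisible by $p$. If $\psi=1$, the hypothesis $p^k\in S_B$ shows that $\widehat{D^l}(\psi)$ is divisible by $p$. Fourier inversion now gives $p\mid |H|D^l(h)$ for every $h$. Since $D^l(h)\in\{0,1\}$, the set $D$ is empty. Hence $A_i*B_j=C_{ij}$. ∎

**Proof of (T2).** We prove (T2) for both factors by induction on $N$, the case $N=1$ being trivial. By symmetry, assume $p^k\in S_B$.

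For any transversal $R$, put $B_R=B\cap(R\times H)$. Lemma 1 gives $A*B_R*F=A*B=1$. Thus the images of $A$ and $B_R$ form a tiling of $\mathbb Z_{N/p}$. Their sets of prime powers are $S_A$ and, by the partition property, $S_B\setminus\{p^k\}$. By induction, $A$ satisfies (T2).

Let $s_1,\dots,s_l\in S_B$ be powers of distinct primes, with $l\ge2$. If none equals $p^k$, characters of order $s_1\cdots s_l$ annihilate every $B_R$. They therefore annihilate $B$, which is a disjoint union of $p$ such sets.

If $s_1=p^k$, let $\psi$ have order $s_2\cdots s_l$. By induction, $\sum_{j\in R}\widehat{B_j}(\psi)=0$ for every $R$. Changing one element of $R$ shows that $\widehat{B_j}(\psi)$ is $F$-periodic. Hence $\sum_j\zeta^j\widehat{B_j}(\psi)=0$, as required.

Every tiling of $\mathbb Z$ by a finite set is periodic (Newman). Taking a period divisible by every prime power $s$ with $\Phi_s\mid A(X)$ proves (T2) in $\mathbb Z$. ∎

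Now consider Łaba's set
$$\Gamma=\Big\{\sum_{s\in S_A}k_s/s:\ 0\le k_s<\Phi_s(1)\Big\}.$$
It has $|A|$ elements. Modulo $1$, each nonzero difference has an order of the form in (T2). So $\Gamma$ is a spectrum for $A$. For a tiling $A\oplus B=\mathbb Z_N$, it depends only on $B$ and $N$.

We also use the following standard lemma.

**Lemma 2.** *Let $\Omega\subset\mathbb R$ be bounded and measurable, and put $A_x=\{a\in\mathbb Z:x+a\in\Omega\}$. If $\Gamma$ is a spectrum for almost every $A_x$, then $\Gamma+\mathbb Z$ is a spectrum for $\Omega$.*

*Proof.* We have $|\Omega|=|\Gamma|$. Parseval's identity on $[0,1]$ and then on $A_x$ gives
$$\sum_{\gamma\in\Gamma,\,k\in\mathbb Z}\Big|\int_\Omega f(x)e(-(\gamma+k)x)\,dx\Big|^2=\int_0^1\sum_\gamma\Big|\sum_{a\in A_x}f(x+a)e(-\gamma a)\Big|^2dx=|\Omega|\,\|f\|^2.$$
A family of unit vectors satisfying Parseval's identity is an orthonormal basis. ∎

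**Passage to $\mathbb R$.** This reduction follows Lagarias–Wang and Dutkay–Lai. We use two published results.

* (Leptin–Müller; Kolountzakis–Lagarias.) If a nonzero compactly supported integrable function tiles $\mathbb R$ with a translation set of bounded density, that set is a finite union of two-sided arithmetic progressions.
* (Skolem–Mahler–Lech.) If no ratio of two of the nonzero numbers $z_1,\dots,z_l$ is a root of unity, and the $c_i$ are not all zero, then $\sum c_iz_i^k$ vanishes for only finitely many integers $k$.

Let a bounded set $\Omega$ tile with translation set $T\ni0$. Since $T$ is uniformly discrete, its progressions have commensurable steps. After scaling,
$$T=\bigsqcup_i\,(t_i+N^{-1}B^{(i)}+\mathbb Z),$$
where $\emptyset\neq B^{(i)}\subset\{0,\dots,N-1\}$, $t_1=0$, and the $t_i$ are distinct modulo $\mathbb Q$. Put $f_i(k)=\sum_{b\in B^{(i)}}e(-kb/N)$. Tiling gives
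$$\Big(\int_\Omega e(-kx)\,dx\Big)\sum_i e(-kt_i)f_i(k)=0\qquad(k\in\mathbb Z\setminus\{0\}).$$
Apply Skolem–Mahler–Lech on each class modulo $N$ where $f_1\neq0$. It shows that the sum of the translates of $1_\Omega$ by $N^{-1}B^{(1)}+\mathbb Z$ has only finitely many nonzero Fourier coefficients. This function is nonzero and takes values in $\{0,1\}$, so it equals $1$ almost everywhere.

After scaling by $N$, we have $A_x\oplus B^{(1)}=\mathbb Z_N$ for almost every $x$. These sets share the spectrum $\Gamma$, and Lemma 2 completes the proof of Theorem A. ∎

## 3. Combinatorial tools

For Theorem B we construct an $n\times n$ matrix of characters as a product of two matrices with orthogonal columns. Each factor requires certain cardinalities in the other to be divisible by its moduli. Sections 3 and 4 produce arrays flexible enough to meet both sets of requirements.

From now on, *moduli* are pairwise coprime square-free integers greater than $1$. For a set $Q$ of moduli, put
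$$[Q]=\prod_{q\in Q}q,\qquad X_Q=\prod_{q\in Q}\mathbb Z_q,\qquad G_Q=\prod_{q\in Q}\mathbb Z_{q^2}.$$
The element $x+qs\in\mathbb Z_{q^2}$, with $0\le x,s<q$, has *low digit* $x$ and *high digit* $s$.

A *word* over $Q$ specifies a low digit at every modulus and a high digit at some moduli. It is *long* at those moduli and *short* at the others. Its *position* in $X_Q$ is its vector of low digits. Its *value* in $G_Q$ is obtained by setting the missing high digits to zero.

Two words are *separated at $q$* in either of these cases:

* both are short at $q$, with different low digits;
* both are long at $q$, with equal low digits and different high digits.

Their values $\alpha,\alpha'$ then satisfy
$$\sum_{y\in I}e\big((\alpha_q-\alpha'_q)y/q^2\big)=0. \tag{1}$$
Here $I$ is any coset of $q\mathbb Z_{q^2}$ in the short case, and any complete residue system modulo $q$ in the long case.

Suppose that the moduli are divided into *blocks*, and that each modulus owns some *colours*. A *plain* word is long everywhere. A word *of colour $c$* is short exactly at the owner of $c$. A **code** over $Q$ is a family of $[Q]$ plain or coloured words, any two of which satisfy one of the following:

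* **(L)** They are separated at a modulus where both are long.
* **(S)** They have the same colour, are separated at its owner, and have equal low digits outside the block of its owner.

The *content* of a code is the multiset of its positions, each marked with its colour or as plain. A marked multiset is *decomposable* if it is a sum of contents of codes. Its *mass* is its cardinality.

**Lemma 3.**

(a) *A plain multiset whose multiplicities are divisible by $[Q]$ is decomposable over $Q$.*

(b) *Let $f$ be a marked multiset on $X_Q\times X_{Q'}$ with no colour owned by $Q$. If each slice $f(x,\cdot)$ is decomposable over $Q'$ and has mass divisible by $[Q]$, then $f$ is decomposable.*

(c) *Let $Q$ lie in one block, and let all elements of $f$ have one colour, owned by $q\in Q$. If all multiplicities are divisible by $[Q]/q$, and all slices $x_q=\mathrm{const}$ have equal mass, then $f$ is decomposable.*

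*Proof.* For (a), fix a position and use every vector of high digits.

For (b), coprimality shows that the number of codes in each slice is divisible by $[Q]$. Take them $[Q]$ at a time. Give them position $x$ on $Q$ and distinct vectors of high digits.

For (c), part (a) decomposes the slices into equally many plain codes over $Q\setminus\{q\}$. Join one code from each slice, making the words short at $q$ and giving them the colour. ∎

If $|Q|\le5$ and an integer $w$ is zero or at least $5[Q]$, the Chinese remainder theorem gives a splitting
$$w=\sum_{q\in Q}w^{(q)},\qquad w^{(q)}\ge0,\qquad w^{(q)}\equiv w\pmod q,\qquad ([Q]/q)\mid w^{(q)}. \tag{2}$$

An *atom* is either a single plain point, or a multiset of one colour with the following property. If $q$ owns the colour, then for every $q'\ne q$ the marginal on $(x_q,x_{q'})$ is independent of $x_q$.

**Lemma 4.** *Let $Q$ lie in one block, with $2\le|Q|\le5$. Let $f$ be a combination of atoms with integer coefficients at least $5[Q]$. Suppose that, for each $q\in Q$, deleting the elements whose colour is owned by $q$ leaves a mass divisible by $q$ on every slice $x_q=\mathrm{const}$. Then $f$ is decomposable.*

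*Proof.* Split each coefficient by (2), obtaining $f=\sum_qf^{(q)}$. The part of $f^{(q)}$ with colours owned by $q$ is decomposable by Lemma 3(c). Each $x_q$-slice of the remainder is decomposable over $Q\setminus\{q\}$, by Lemma 3(a),(c) and the definition of an atom. Its mass is divisible by $q$, since $f^{(q)}\equiv f\pmod q$. Apply Lemma 3(b). ∎

A *line* in a product set is obtained by varying one coordinate.

**Lemma 5.** *Let $k_1,\dots,k_r$ be pairwise coprime. In a $v_1\times\dots\times v_r$ grid, prescribe a residue modulo $k_j$ for each line in direction $j$. For every real $c$, there is an integer array whose line sums have these residues and whose entries are within $\prod_j(2+\lceil k_j/v_j\rceil)$ of $c$.*

*Proof.* Satisfy each direction separately, and combine the arrays entrywise by the Chinese remainder theorem to obtain $w$.

In $\mathbb R^{v_j}$ take the basis consisting of the vectors $\delta_i-\delta_{i+1}$ and one integer vector of sum $k_j$ with entries in $[0,\lceil k_j/v_j\rceil]$. Adding tensor products of these basis vectors preserves all the residues. Expand $c-w$ in the tensor basis, round the coefficients to integers, and add the result to $w$. ∎

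**Lemma 6.** *Let $a,b\ge3$ be odd and coprime. On any grid with all sides at least $8a^2b^2$, there is a map $\sigma$ to the disjoint union $\mathbb Z_a\sqcup\mathbb Z_b$ with these properties. Every symbol occurs on every line. For all $x\in\mathbb Z_a$ and $x'\in\mathbb Z_b$, the function*
$$a\,1_{\sigma=x}+b\,1_{\sigma=x'} \tag{3}$$
*has mean $1$ on every line.*

*Proof.* It suffices that, on each line, the symbols of $\mathbb Z_a$ have equal positive frequencies, and likewise those of $\mathbb Z_b$.

First take $\alpha=2ab$ columns and $\beta=3ab+a+b$ rows. Mark $a+2ab$ cells in each of $ab+b-a$ columns, and $a+ab$ cells in each other column. The total is $ab\beta$. Placing the marks in cyclically consecutive rows, column after column, gives each row $ab$ marks.

Thus every line has a positive multiple of $a$ marked cells and a positive multiple of $b$ unmarked cells. View the marked cells as edges of a bipartite graph, and split its vertices into vertices of degree $a$. König's edge-colouring theorem labels these edges by $\mathbb Z_a$ with equal frequencies on each line. Label the unmarked cells similarly by $\mathbb Z_b$. This defines $\sigma_0$ on $\mathbb Z_\alpha\times\mathbb Z_\beta$.

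The numbers $\alpha,\beta$ are coprime and $\alpha\beta\le8a^2b^2$. So each side length of the given grid is a nonnegative integer combination of them. Accordingly, let $\pi_i$ map the $i$th side to $\mathbb Z_\alpha\times\mathbb Z_\beta$ by listing whole copies of the two coordinate subgroups. Put $\sigma(y)=\sigma_0(\sum_i\pi_i(y_i))$. Each line then lists whole rows and columns of $\sigma_0$. ∎

## 4. Arrays that are codes in every direction

For integers $K\ge0$ and $r\ge2$, put
$$J=10K+50,\qquad B=1+\lceil J\log(20Jr^2)\rceil,\qquad \tau(K,r)=5(B+1).$$
It will be essential that $\tau$ grows only logarithmically in $r$. All asymptotics refer to $P\to\infty$ with $K,r$ fixed.

**Proposition 7.** *For large $P$ there are disjoint sets of moduli $Q_j=\{p_{j,1},\dots,p_{j,\tau}\}$, $1\le j\le r$, each divided into blocks of five, with $p_{j,t}\le2P$ and $[Q_j]\le P^{5J+2}$, and with the following property.*

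*Let $d_1,\dots,d_\tau\le P^K$ be positive integers coprime to the moduli, and let $p_{j,t}$ own $d_t$ colours. Then there are functions $m_0,\dots,m_\tau:X=\prod_jX_{Q_j}\to\mathbb Z_{\ge0}$ such that:*

1. *Their nonzero values are at least $P^6$, and those of $m_0$ are at least $P^{2K+6}$.*
2. *Fix $j$ and all coordinates outside $Q_j$. On the resulting "$j$-fibre", take $m_0(x)$ plain copies of $x$, and $m_t(x)$ copies in each colour of $p_{j,t}$ for every $t\geq1$. This multiset is the content of a code over $Q_j$.*

*The moduli involve $O(1)$ primes and can avoid any prescribed $O(1)$ primes.*

*Proof.* **Step 1: the moduli.** Put $\theta_s=(1-1/J)^{B-s}$ for $1\le s\le B$, and $\theta_0=J\theta_1$. Then
$$\theta_0\le\frac1{20r^2},\qquad J-1\le\sum_{s=1}^B\theta_s\le J,\qquad \theta_0+\sum_{1\le l<s}\theta_l\ge(J-1)\theta_s. \tag{4}$$
A prime *of size $\theta$* is a prime in $[P^\theta,2P^\theta]$. The number of these tends to infinity, so all primes below can be chosen distinct and outside the forbidden set.

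For $s\le B$, block $s$ of $Q_j$ consists of five primes of size $\theta_s$. Call three of them *sparse* and two *dense*. Block $B+1$ consists of primes $a_j,b_j$ of size $\theta_0$ and three sparse moduli
$$Y_{j,i}=\prod_{l\ne j}y_{j,l,i}\qquad(i=1,2,3),$$
where the $y_{j,l,i}$ are primes of size $5\theta_0$. Identify $\mathbb Z_{Y_{j,i}}$ with $\prod_l\mathbb Z_{y_{j,l,i}}$. Number the moduli in the same way for every $j$.

By (4), the product of all moduli in block $B+1$, over all $j$, is at most $P$. The stated size bounds follow.

**Step 2: the total multiplicity.** For $s\le B$, apply Lemma 6 to the $3r$ sparse coordinates of block $s$, using consecutive odd numbers just above $P^{\theta_s/5}$. Formula (3) gives a function $h_s$ with mean $1$ along each of these coordinates and with nonzero values at least $P^{\theta_s/5}$.

For each $l$, apply Lemma 6 with $a_l,b_l$ to the coordinates of the primes $y_{j,l,i}$, where $j\ne l$ and $i\le3$. Call the resulting map $\sigma_l$. Put
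$$h_{B+1}(x)=\prod_{l=1}^r\big(a_l1_{\sigma_l=x_{a_l}}+b_l1_{\sigma_l=x_{b_l}}\big),\qquad m=\prod_{s=1}^{B+1}h_s,\qquad m^{(s)}=\prod_{k\ne s}h_k.$$
By (4), every nonzero value of $m^{(s)}$ is at least $P^{2K+9}$.

On a $j$-fibre, $\sigma_j$ is constant. We describe the case $\sigma_j\in\mathbb Z_{a_j}$; in the other case, exchange $a_j$ and $b_j$. On this fibre, $m$ vanishes off the hyperplane $x_{a_j}=\sigma_j$. On the hyperplane,
$$m=a_jF_1(x_1)\cdots F_{B+1}(x_{B+1}).$$
Here $x_s$ lists the coordinates in block $s$ of $Q_j$, with $x_{a_j}$ omitted. For $s\le B$, $F_s$ is the restriction of $h_s$, while $F_{B+1}$ is the product of the factors with $l\neq j$ in $h_{B+1}$. Each $F_s$ depends only on its three sparse coordinates and has mean $1$ along each. Let $D_s$ be the number of possible values of $x_s$.

**Step 3: a reserve for each block.** Work on this hyperplane. For $s\le B$ and $s\le k\le B+1$, put
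$$\Pi_{s,k}=a_j\prod_{l\le k,\ l\ne s}F_l.$$
We construct nonnegative integer functions $c_{s,k}$ of the same variables, with $c_{s,k}=(\frac1{4B}+o(1))\Pi_{s,k}$ and
$$c_{s,s}\equiv\Pi_{s,s}\pmod{D_s};\qquad D_k\mid c_{s,k},\quad \sum_{x_k}c_{s,k}=D_kc_{s,k-1}\quad(k>s). \tag{5}$$
Obtain $c_{s,s}$ by rounding $\Pi_{s,s}/(4B)$ to the required residue class, keeping zeros. For $k>s$, the values $c_{s,k-1}F_k(x_k)$ sum to $D_kc_{s,k-1}$. Round them up or down to multiples of $D_k$, preserving this sum.

The relative errors are $o(1)$. Indeed, for $k\le B$, (4) shows that nonzero values of $\Pi_{s,k}$ are at least $P^{9\theta_k}$, whereas $D_k\le32P^{5\theta_k}$. For $k=B+1$, they are at least $P^9$, whereas $D_k\le P$.

Use a fixed rounding rule, and extend $c_{s,B+1}$ by zero off the hyperplane. Doing this on every $j$-fibre defines a function $\rho_{j,s}$ on $X$. Its construction never uses $h_s$. Therefore it is independent of block $s$ in *all* directions, and
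$$\rho_{j,s}=\Big(\frac1{4B}+o(1)\Big)m^{(s)}.$$

**Step 4: the functions $m_t$.** There are three cases.

*(i) The index $t$ lies in a block $s\le B$.* For each $j$, choose a dense prime $v_j\ne p_{j,t}$ in that block. Put $m_t=h_sw_t$, where $w_t$ depends on block $s$ only through $x_{v_1},\dots,x_{v_r}$. Set $w_t=0$ where $m^{(s)}=0$. Elsewhere, Lemma 5 lets us choose $w_t\in[P^6,2P^6]$ with
$$d_t\sum_{x_{v_j}}w_t\equiv v_j\rho_{j,s}\pmod{p_{j,t}}\qquad\text{for all }j. \tag{6}$$
The rounding error here is at most $4^r$.

*(ii) $p_{j,t}=Y_{j,i}$.* Put $m_t=h_{B+1}w_t$, with $w_t$ independent of block $B+1$. Set $w_t=0$ where $m^{(B+1)}=0$. Elsewhere choose $w_t\in[P^6,2P^6]$ with
$$d_tw_t\equiv m^{(B+1)}\pmod{\textstyle\prod_jY_{j,i}}. \tag{7}$$

*(iii) $p_{j,t}=b_j$; the case of $a_j$ is symmetric.* We support $m_t$ on
$$S=\{x:\ m^{(B+1)}(x)>0,\ \sigma_l=x_{a_l}\in\mathbb Z_{a_l}\text{ for all }l\},$$
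and make it independent of every $x_{b_l}$. Fix all coordinates except those of $Y_{j,1},Y_{j,2},Y_{j,3}$, in such a way that $m^{(B+1)}>0$ and $\sigma_j=x_{a_j}$. The resulting set meets $S$, because every symbol occurs on every line in Lemma 6. We can therefore prescribe $m_t$ modulo $b_j$ so that, on each such set,
$$d_t\sum m_t\equiv a_jY_{j,1}Y_{j,2}Y_{j,3}\,m^{(B+1)}=\sum m\pmod{b_j}. \tag{8}$$
These requirements involve no $x_{b_l}$. Combine them over $j$ by the Chinese remainder theorem, taking values in $[P^6,2P^6]$ on $S$.

Finally, put $m_0=m-\sum_{t\ge1}d_tm_t$. For $t$ in block $s$, we have $d_tm_t\le2P^{K+6}h_s$, and $m_t$ vanishes where $m$ does. Thus $d_tm_t=o(m)$, which proves assertion 1.

**Step 5: decomposition.** Fix a $j$-fibre, say with $\sigma_j\in\mathbb Z_{a_j}$. No colour of $a_j$ occurs on it. Let $f$ be its marked multiset, viewed on the hyperplane $x_{a_j}=\sigma_j$.

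For $s\le B$, let $E_s$ consist of all elements with colours from block $s$, together with enough plain elements to make the total multiplicity $\rho_{j,s}F_s$. Put
$$f_s=f-E_1-\dots-E_s.$$
The estimates above show that these are nonnegative multisets. They also show that the nonzero plain multiplicities of $E_s$ and $f_B$ exceed $P^6$.

*For fixed $x_1,\dots,x_{s-1}$, the multiset $E_s$ is decomposable over blocks $s,\dots,B+1$.* First fix every variable except $x_s$. In case (i), $F_s1_{x_{v_j}=v}$ is an atom, since any two-coordinate marginal sums over a sparse coordinate. The congruences required by Lemma 4 are exactly (6). So this slice is decomposable over block $s$. Now apply Lemma 3(b) successively to blocks $B+1,B,\dots,s+1$. At block $k$, the relevant mass is $c_{s,k}D_s\prod_{l>k}D_l$, which is divisible by $D_k$ by (5).

*For fixed $x_1,\dots,x_B$, the multiset $f_B$ is decomposable over the four remaining moduli.* Apply Lemma 4. The coloured atoms are $F_{B+1}$ in case (ii) and the $b_j$-lines in case (iii). The required congruences follow from (7) and (8), since the total multiplicities of each $E_s$ are divisible by $D_{B+1}$.

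We now show, by downward induction on $s$, that $f_s$ is decomposable for fixed $x_1,\dots,x_s$. The mass of such a slice is
$$\Big(a_jF_1\cdots F_s-\sum_{l\le s}c_{l,s}F_l\Big)\prod_{k>s}D_k,$$
which is divisible by $D_s$ by (5). Lemma 3(b) therefore lets us release $x_s$. Adding $E_s$ gives the assertion for $f_{s-1}$.

Thus $f$ is decomposable over $Q_j\setminus\{a_j\}$. Its mass is $[Q_j]$, so one more application of Lemma 3(b) makes it the content of a single code over $Q_j$. ∎

## 5. Proof of Theorem B

### 5.1 Parameters

Put $\tau=\tau(257,r)$, $r'=\tau+2$ and $\tau'=\tau(0,r')$. By logarithmic growth, we can fix $r$ so large that
$$r\ge2(\tau'+1)(2r'+1). \tag{9}$$
Then take $P$ large.

Apply Proposition 7 with parameters $(0,r')$ and one colour per modulus. Denote the result by $Q'_j$, $X'$ and $m'_0,\dots,m'_{\tau'}$. Choose further distinct primes
$$u_j\in[P^2,2P^2],\qquad q_j\in[20r'P^2,40r'P^2]\qquad(1\le j\le r').$$
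Put $R_j=Q'_j\cup\{q_j,u_j\}$ and $d_j=[R_j]\le P^{257}$.

Apply Proposition 7 again, with parameters $(257,r)$, new primes, and these $d_1,\dots,d_\tau$. Denote the result by $Q_i=\{p_{i,t}\}$, $X$ and $m_0,\dots,m_\tau$. Identify the colours of $p_{i,j}$ with $X_{R_j}$.

The nonzero values of $m_0$ exceed the product of the coprime numbers $d_{\tau+1},d_{\tau+2}$. So we can write
$$m_0=d_{\tau+1}m_{\tau+1}+d_{\tau+2}m_{\tau+2}$$
with nonnegative integer functions $m_{\tau+1},m_{\tau+2}$.

Let $Q=\bigcup Q_i$, $R=\bigcup R_j$ and $n=[Q][R]$. We will construct $n$ rows and $n$ columns, with labels $a$ and $\lambda$ in $G_Q\times G_R\cong\mathbb Z_{n^2}$, such that
$$H(a,\lambda)=\chi_Q(a,\lambda)\chi_R(a,\lambda),\qquad \chi_S(a,\lambda)=e\Big(\sum_{p\in S}a_p\lambda_p/p^2\Big),$$
satisfies $HH^*=nI$.

### 5.2 Words on the two extra primes

Fix $j$ and write $q=q_j$, $u=u_j$. For $0\le\xi<q$, let $g(\xi)$ be its remainder modulo $u$. Each of the following is a family of $qu$ pairwise separated words. Entries are (low digit, high digit), and a dash means short.

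| Sort | At $q$ | At $u$ | Range |
|---|---|---|---|
| 0 | $(\xi,s)$ | $(g(\xi),-)$ | all $s$; $\xi$ in a transversal of the fibres of $g$ |
| 1 | $(\xi,-)$ | $(g(\xi),z)$ | all $\xi,z$ |
| 2 | $(\xi,s)$ | $(g(\xi),z)$ | all $s,z$; one fixed $\xi$ |

**Lemma 8.** *For every integer $M\ge P^6$, there are $M$ such families and nonnegative integer functions $M_0,M_1,M_2$ of $\xi$, with*
$$M_0+M_1+M_2=M,\qquad \frac M{20r'}\le M_1,M_2\le\frac M{4r'},$$
*such that the families together contain $uM_0(\xi)$ words of sort 0 for each $\xi$, and $M_k(\xi)$ words of sort $k$ for each $(\xi,z)$ and $k=1,2$.*

*Proof.* Put $\eta=1/(10r')$. The fibres of $g$ have size $\kappa$ or $\kappa+1$, where $10r'\le\kappa\le40r'$. Choose a constant $M_1\equiv M\pmod q$ within $q$ of $\eta M$. Put
$$L=\frac{M-M_1}q,\qquad w=\Big\lfloor\frac{(1-\eta)L}{\kappa+1}\Big\rfloor,\qquad S(\xi)=\frac{\kappa(\kappa+1)w}{|g^{-1}(g(\xi))|}.$$
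The sum of $S$ is the same on every fibre of $g$. We can therefore choose $\sum_\xi S(\xi)$ transversals that use each $\xi$ exactly $uS(\xi)$ times.

Take the corresponding families of sort 0, together with $M_1$ families of sort 1 and $L-S(\xi)$ families of sort 2 at each $\xi$. Their number is $M_1+qL=M$. The counts hold with $M_0=qS$ and $M_2=q(L-S)$. The bounds follow from $\eta L\le L-S\le(2\eta+o(1))L$. ∎

Fix one such choice for each $j$ and $M$.

### 5.3 Units and packets

A *site* is a point
$$(x,\xi,z)\in X'\times\prod_j\mathbb Z_{q_j}\times\prod_j\mathbb Z_{u_j}.$$
For each $0\le t\le\tau'$, place $M=m'_t(x)$ objects, called *units*, at this site. There are $[R]$ units altogether.

Give these $M$ units vectors $(k_1,\dots,k_{r'})\in\{0,1,2\}^{r'}$ with at most one nonzero entry, so that exactly $M_k(\xi_j)$ of them have $k_j=k$. Lemma 8 permits this and leaves at least $M/2$ zero vectors.

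The *kind* of a unit is $(t,k_1,\dots,k_{r'})$. The number of units of a given kind at a site is independent of $z$. It is zero or at least $P^6/(20r')$.

For each $j$, construct a family $\mathcal W_j$ of words over $R$ as follows.

1. Fix, in every possible way, the site coordinates outside $R_j$. For $l\ne j$, make the word short on $Q'_l\cup\{q_l\}$ with those low digits. Give it the digits $(g(\xi_l),z_l)$ at $u_l$.
2. Extend it by each word of the code on the corresponding $j$-fibre of $X'$.
3. Extend the $M=m'_t(x)$ resulting words with given $x,t$ by the $M$ families of Lemma 8, using one family for each word.

The $[R]$ words of $\mathcal W_j$ are pairwise separated, at the first stage where their choices differ. By Lemma 8, they can be matched bijectively with the units so that the word of each unit has these properties:

* its low digits are $x$, $\xi_l$ and $g(\xi_l)$, as given by the unit's site;
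* its high digit at $u_l$ is $z_l$, except that it is short at $u_j$ when $k_j=0$;
* the set of moduli where it is short depends only on $j$ and the unit's kind.

Call two units of the same kind *$j$-equivalent* if their sites agree, except that $z_j$ may differ when $k_j=0$. Permuting the words within such a class preserves the three properties.

By (9), we can assign to each kind its own two indices $i,i'\le r$. We divide its units into *types* $i$ and $i'$ so that:

$(*)$ For $j\le\tau$, the number of type $i$ units in each $j$-equivalence class is divisible by $p_{i,j}$, and likewise for $i'$.

To do this, fix $x,\xi$ and the kind, and suppose there are $V>0$ such units per site. Apply Lemma 5 to the number of type $i$ units, with target $V/2$. In direction $j\le\tau$, use the modulus $p_{i,j}p_{i',j}\le4P^2$. Use side length $u_j$ if $k_j=0$, and side length $1$ otherwise. At most one $k_j$ is nonzero, so the error is $O(P^2)$. Thus $(*)$ holds, and every nonzero count of one type at a site exceeds $5(2P)^5$.

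**Packets.** For each block $S$ of $Q_i$, we partition the type $i$ units into *packets*, each identified with $X_S$. We require that each packet line in direction $p_{i,j}$ consist of $j$-equivalent units.

To obtain the partition, split the count at every site by (2), using the moduli in $S$. Divide the part belonging to $p=p_{i,j}$ into bundles of $[S]/p$ units at a single site. By $(*)$, the number of these bundles in each $j$-equivalence class is divisible by $p$. Join them $p$ at a time. Use the $p$-coordinate to index the bundles, and the other coordinates to index the units within each bundle.

### 5.4 Rows

A *row* is a pair $(U,y)$, where $U$ is a unit and $y\in X_Q$. Its type $i$ is the type of $U$. There are $n$ rows.

For each $j\le r'$, partition the rows into *$j$-cells* of size $[Q]$.

* If $j\le\tau$, let $U$ run over a packet line in direction $p_{i,j}$, fix $y_{p_{i,j}}$, and let the other coordinates of $y$ vary.
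* If $j>\tau$, fix $U$ and let $y$ vary.

In the first case, a packet line gives as many cells as it has units. Distribute the $\mathcal W_j$-words of those units bijectively among these cells. In the second case, give the cell the word of $U$. Thus the $j$-cells correspond bijectively to $\mathcal W_j$.

Define the label $a$ of a row $(U,y)$ of type $i$ by this table.

| Modulus $p$ | Low digit | High digit |
|---|---|---|
| $p\in Q_i$ | $y_p$ | $p$-coordinate of $U$ in its packet for the block of $p$ |
| $p\in Q\setminus Q_i$ | $0$ | $y_p$ |
| $p\in R_j\setminus\{u_j\}$ | $p$-coordinate of the site | that of the word of the row's $j$-cell, or $0$ if short |
| $p=u_j$ | $g(\xi_j)$ | $z_j$ |

### 5.5 Columns

Let $\Gamma_j\subset G_R$ be the product set whose factor at $p$ is:

* $\mathbb Z_{p^2}$ if $p\in R_j$;
* $\{0,\dots,p-1\}$ if $p=u_l$ with $l\ne j$;
* $p\mathbb Z_{p^2}$ otherwise.

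At each $x\in X$, place $m_j(x)$ copies of $\Gamma_j$. Their elements are the *columns of type $j$*. Since $|\Gamma_j|=d_j[R]$ and $\sum_x\sum_{j\geq1}d_jm_j(x)=[Q]$, there are $n$ columns.

For each row type $i$, partition each copy of $\Gamma_j$ into *$i$-cells* of size $[R]$. At each $p\in R_j$, fix the low digit if the $\mathcal W_j$-words of type $i$ units are short at $p$. Otherwise fix the high digit. The vector of fixed digits, $c\in X_{R_j}$, is the cell's *index*.

Take the codes on all $i$-fibres of $X$. Extend their words to $Q$ by making them short outside $Q_i$, with the fibre's fixed coordinates as low digits. Match the words at position $x$ bijectively with the $i$-cells at $x$, as follows:

* a cell of type $j\le\tau$ and index $c$ receives a word with the colour $c$ of $p_{i,j}$;
* a cell of type $j>\tau$ receives a plain word.

The counts agree by Proposition 7.

The $G_R$-label of a column is its element of $\Gamma_j$. Its $G_Q$-label has low digits $x$. On $Q_i$, its high digits are those of the word of its $i$-cell. All unspecified high digits are zero.

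### 5.6 Orthogonality

A *rectangle* is a product $C\times D$, where $C$ is a $j$-cell of rows of type $i$, and $D$ is an $i$-cell of columns of type $j$. The rectangles partition the matrix. Each has $n$ entries, so there are $n$ of them.

Let $\alpha_C\in G_R$ and $\beta_D\in G_Q$ be the values of the words of $C$ and $D$. On $C\times D$,
$$\chi_Q(a,\lambda)=\chi_Q(a,\beta_D),\qquad \chi_R(a,\lambda)=\varepsilon_D(U)\,\chi_R(\alpha_C,\lambda). \tag{10}$$
Here $\varepsilon_D(U)=e(z_jc_{u_j}/u_j)$ if $k_j=0$, where $c$ is the index of $D$. Otherwise $\varepsilon_D(U)=1$.

We check (10) one modulus at a time.

* On $Q_i$, the label $\lambda$ equals $\beta_D$.
* At $p\in Q\setminus Q_i$, they agree modulo $p$, and $p\mid a_p$.
* On $R_j\setminus\{u_j\}$, and at each $u_l$ with $l\ne j$, the label $a$ equals $\alpha_C$.
* At the other moduli $p\in R\setminus R_j$, they agree modulo $p$, and $p\mid\lambda_p$.
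* At $u_j$, they agree unless $k_j=0$. In that case they differ by $u_jz_j$, and $\lambda_{u_j}$ has low digit $c_{u_j}$.

Consequently $H=\Psi\Theta^{\mathsf T}$, where the $n\times n$ matrices $\Psi,\Theta$ have columns
$$\psi_{C,D}=1_C\,\varepsilon_D\,\chi_Q(\cdot,\beta_D),\qquad \vartheta_{C,D}=1_D\,\chi_R(\alpha_C,\cdot).$$
Take two distinct rectangles $C\times D$ and $C'\times D'$.

**The vectors $\vartheta$ are orthogonal.** We may assume that $D\cap D'\ne\emptyset$. Then $D,D'$ are product subsets of one copy of $\Gamma_j$, and $C,C'$ are distinct $j$-cells. The words of $C,C'$ are separated at some $p$. The $p$-factor of $D\cap D'$ is a coset of $p\mathbb Z_{p^2}$ in the short case, and a complete residue system modulo $p$ in the long case. The inner product vanishes by (1).

**The vectors $\psi$ are orthogonal.** We may assume that $C\cap C'\ne\emptyset$. Then the row type $i$ is common, and $D,D'$ are distinct $i$-cells. There are three cases for their words.

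*They come from different $i$-fibres.* They are then separated at some $p\notin Q_i$, where both are short. Within $C\cap C'$, vary only $y_p$. The factors $\varepsilon$ stay constant, and $a_p$ runs over $p\mathbb Z_{p^2}$. Apply (1).

*They satisfy (L) at $p\in Q_i$.* Since both words are long at $p$, neither $C$ nor $C'$ restricts $y_p$. Varying only $y_p$ makes $a_p$ run over a complete residue system modulo $p$. Apply (1).

*They come from one fibre and satisfy (S).* Then $D,D'$ have the same type $j\le\tau$ and the same index. Hence $C=C'$ and $\varepsilon_D=\varepsilon_{D'}$. Put $p=p_{i,j}$, fix $y$, and let $U$ run over the packet line defining $C$. Then $a_p$ runs over a coset of $p\mathbb Z_{p^2}$.

The other labels in the block of $p$, and those on $Q\setminus Q_i$, stay constant. In the other blocks of $Q_i$, only high digits can change. They do not affect $\chi_Q(a,\beta_D-\beta_{D'})$, because (S) says that the words have equal low digits there. Again (1) applies.

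We have proved $\Psi^*\Psi=[Q]I$ and $\Theta^*\Theta=[R]I$. Both matrices are square, so $HH^*=nI$. In particular, the row labels are distinct. They form a spectral set $A\subset\mathbb Z_{n^2}$ of size $n$.

### 5.7 The set does not tile

Represent $A$ in $\{0,\dots,n^2-1\}$, and put $L=\prod_j[Q'_j]$. The distribution of $A$ modulo $L$ is proportional to $m'=\sum_tm'_t$ on $X'\cong\mathbb Z_L$.

The function $m'$ has mean $1$ on every $j$-fibre, and $r'\ge2$. So $A$ is equidistributed modulo each $[Q'_j]$. Hence $\Phi_p\mid A(X)$ for every prime $p\mid L$.

Since $L$ is square-free, (T2) would give $\Phi_d\mid A(X)$ for every divisor $d>1$ of $L$. Then $m'$ would be constant. This is impossible, because its mean is $1$ and its nonzero values are at least $P^6$.

Thus $A$ fails (T2). By Theorem A, it does not tile $\mathbb Z$.

By Lemma 2, $\Omega=A+[0,1)$ is spectral. A tiling of $\mathbb R$ by $\Omega$ would restrict, on almost every coset of $\mathbb Z$, to a tiling by translates of $A$. Therefore $\Omega$ does not tile $\mathbb R$. ∎

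## 6. Proof of Theorem C

Tiles are spectral by §2. Conversely, let $N$ be square-free, and let $A\subset\mathbb Z_N$ have size $n$ and spectrum $\Lambda$.

Suppose an odd prime $p$ divides $N$ but not $n$. Write $\mathbb Z_N=\mathbb Z_p\times H$, and write characters as $(k,\psi)$. Fix $t\ne0$ in $\mathbb Z_p$. In the basis $\Lambda$, multiplication by the character $(t,1)$ has a unitary matrix $U$ with entries
$$U_{(k,\psi),(k',\psi')}=n^{-1}\widehat A(t+k'-k,\psi'\bar\psi).$$
If $k\ne k'$, orthogonality and Galois conjugation give $\widehat A(l,\psi'\bar\psi)=0$ for all $l\ne0$. It follows that
$$\widehat A(0,\psi'\bar\psi)=p\,\widehat{A_0}(\psi'\bar\psi).$$
Hence $U=E+S$, where $E$ is supported on $k=k'$, $S$ is supported on $k-k'=t$, and $(n/p)S$ has algebraic integer entries.

The residues $0,t,-t$ are distinct. Comparing the corresponding entries in $U^*U=UU^*=I$ gives
$$E^*E+S^*S=I,\qquad SE^*=0.$$
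Thus $S=SS^*S$, so $S^*S$ is a projection. If $S\ne0$, then $(n/p)^2$ is an eigenvalue of a matrix of algebraic integers. This contradicts $p\nmid n$.

So $S=0$ for every $t\neq0$. This means that $\widehat A(0,\psi'\bar\psi)=0$ for all pairs of distinct elements of $\Lambda$. Therefore $A$ projects injectively onto a spectral subset of $H$.

Repeating this step, we reach a quotient $\mathbb Z_{N'}$ in which every odd prime factor of $N'$ divides $n$. Since $n\le N'$, either $N'=n$, or $N'=2n$ with $n$ odd. In the latter case, no two elements of the image differ by $n$: orthogonality of their rows would make a sum of $n$ signs vanish.

In both cases, $A$ is a complete residue system modulo $n$. Hence $A\oplus n\mathbb Z_N=\mathbb Z_N$. ∎
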